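\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\M}{\mathrm M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\capa}{Cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Maximal operators along rational directions]{Maximal functions and
singular integrals along rational directions in $\R^n$}
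\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Nikodym maximal conjecture for thin tubes has recently been proved in all
dimensions. The corresponding problem for line segments in $N$ directions is
more singular. For $n\ge3$, sharp bounds have appeared only for $p\le2$, even
when the directions form a uniform grid. We determine, up to a factor $N^\eps$,
the $L^p(\R^n)$ norms of the directional maximal function and of the maximal
directional Hilbert transform along the grid, for all $n$ and all $1<p<\infty$.
The upper bounds hold for every set of $N$ directions whose nonzero wedge
products have size at least $\exp(-N^{o(1)})$. The main new tool is a joints
inequality for long tubes with only a logarithmic loss in the transversality,
which we obtain from quaternionic pluripotential theory.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the growth of maximal averages and singular integrals along
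lines in $\R^n$ as the number of directions tends to infinity. For a unit vector
$v$ and a finite set $\Omega\subset\mathbb S^{n-1}$ let
\[
\M_{v,r}f(x)\coloneqq\frac1{2r}\int_{-r}^r|f(x+tv)|\dd t,\qquad
\M_vf\coloneqq\sup_{r>0}\M_{v,r}f,\qquad
\M_\Omega f\coloneqq\max_{v\in\Omega}\M_vf .
\]
Fix also a symbol $m\in C^\infty(\R\setminus\{0\})$ with
$|m^{(k)}(t)|\le C_k|t|^{-k}$ for all $k\ge0$, and put
\[
\widehat{T_vf}(\xi)\coloneqq m(\xi\cdot v)\widehat f(\xi),\qquad
T_\Omega f\coloneqq\max_{v\in\Omega}|T_vf| .
\]
The symbol $m=-i\operatorname{sgn}$ gives the maximal directional Hilbert
transform $H_\Omega$.

Suppose that $\Omega$ is a $\delta$-net, so that $N=\#\Omega\sim\delta^{1-n}$,
and let $f$ be the indicator of the unit ball. Then $\M_\Omega f(x)$ and
$H_\Omega f(x)$ are at least $c/|x|$ for $2\le|x|\le c/\delta$. Hence both
operators have $L^p$ norm at least $cN^{\nu(p)}$, where
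\[
\nu(p)\coloneqq\max\Big\{0,\frac{n-p}{p(n-1)}\Big\}.
\]
The basic question is whether this example is essentially the worst, that is,
whether
\begin{equation}\label{e:conj}
\|\M_\Omega\|_{L^p(\R^n)}+\|T_\Omega\|_{L^p(\R^n)}\lesssim_\eps N^{\nu(p)+\eps},
\qquad 1<p<\infty .
\end{equation}
The critical exponent is $p=n$. The survey \cite{DPsurvey} describes the problem
and its ties to differentiation theory.

In the plane, \eqref{e:conj} for averages along equally spaced directions goes
back to C\'ordoba \cite{Cor} and Str\"omberg \cite{Str}. Katz \cite{Katz} treated
arbitrary directions, and Demeter \cite{Dem2} found the sharp $L^2$ bound for
singular integrals. In higher dimensions the known sharp results rest on $L^2$
orthogonality. For nets they are due to Barrionuevo \cite{Bar}, Demeter
\cite{Dem3} and, with no loss, Kim \cite{Kim}. For arbitrary sets, Di Plinio and
Parissis \cite{DPalg} treated single scale averages, and Kim and Pramanik
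\cite{KP} treated $H_\Omega$. Kim \cite{Kim} points out the lack of any sharp
result for nets when $p>2$. Interpolation with $L^\infty$ gives only
$\|\M_\Omega\|_{L^n}\lesssim N^{(n-2)/(n(n-1))}$.

One reason is that \eqref{e:conj} for nets implies the Nikodym maximal conjecture
for $\delta$-tubes. That obstacle has now been removed. After the work of Wang
and Zahl \cite{WaZa} and of OpenAI \cite{OAI} in $\R^3$, the quaternionic
Monge--Amp\`ere equation entered the subject in OpenAI's proof of local smoothing;
see the account by X.~Wang \cite{XW}. Lu \cite{Lu} gives a polylogarithmic Nikodym
bound in every dimension, and deduces mixed norm estimates for $\M_v$ with a
finite exponent in $v$.

Tubes of dimensions $1\times\delta$, however, do not see frequencies beyond
$1/\delta$. There the average along $v$ is a multiplier concentrated near
$v^\perp$, and many of these hyperplanes may share a line. This happens for the
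standard uniform grid
\[
\Omega_H\coloneqq\Big\{\frac k{|k|}:\ k\in\Z^n,\ \max_i|k_i|=H\Big\},\qquad
\#\Omega_H\sim H^{n-1},
\]
where about $H^{n-2}$ of them do. Our main result allows any pattern of exact
linear dependences. It is stated in terms of
\[
\Delta(\Omega)\coloneqq\min\big\{|v_1\wedge\dots\wedge v_k|:\ 1\le k\le n,\
v_1,\dots,v_k\in\Omega\text{ linearly independent}\big\}.
\]

\begin{theorem}\label{t:main}
Let $n\ge2$, $1<p<\infty$ and $\eps>0$. There is $C=C(n,p,\eps,m)$ such that
every set $\Omega\subset\mathbb S^{n-1}$ of $N$ directions satisfies
\[
\|\M_\Omega\|_{L^p(\R^n)}+\|T_\Omega\|_{L^p(\R^n)}
\le C\,N^{\nu(p)+\eps}\Big(\log\frac e{\Delta(\Omega)}\Big)^{C}.
\]
\end{theorem}

A nonzero wedge product of integer vectors has length at least $1$. Thus
$\Delta(\Omega)\ge(\sqrt n H)^{-n}$ whenever the directions of $\Omega$ are
parallel to integer vectors with entries at most $H$ in absolute value. Together
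with the example above, this settles the problem for the grid.

\begin{theorem}\label{t:grid}
Let $n\ge2$ and $1<p<\infty$. As $H\to\infty$, the $L^p(\R^n)$ norms of the
maximal function and of the maximal Hilbert transform along $\Omega_H$ are both
$H^{\max\{0,\,n/p-1\}+o(1)}$.
\end{theorem}

\begin{remark}
Theorem~\ref{t:main} needs no equidistribution. It gives \eqref{e:conj} for any
$N$ rational directions of height $\exp(N^{o(1)})$, for instance for the finite
stages of products of middle thirds Cantor sets. It does not settle
\eqref{e:conj} for all finite sets, or even for all nets. It shows that a
counterexample would have to contain independent directions with wedge product
smaller than $\exp(-N^c)$.
\end{remark}

The proof is by induction on the dimension. We consider many segments with large
overlap and use the distinction of Bourgain and Guth \cite{BG}. A point is
\emph{narrow} if a substantial part of the segments through it lie in a
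hyperplane, and \emph{broad} otherwise. At narrow points the induction hypothesis
applies, provided that the hyperplane does not change too often along a segment.
If it does, two different subspaces are active at the same place and we pass to
their intersection. This step is modelled on the nondivergence argument of
Kleinbock and Margulis \cite{KM}.

For the broad points we show that they essentially fill out balls large enough
for the tube estimate to apply. The multilinear Kakeya inequality \cite{Guth} is
too weak for this purpose, because it loses a power of $\Delta(\Omega)$. On the
other hand, the joints theorem for lines \cite{GK,Zhang} has no such loss.
Proposition~\ref{p:joints} is an inequality between the two, in which the loss is
logarithmic once the tubes are long enough. Its proof uses quaternionic
plurisubharmonic functions. The idea of applying these to Kakeya type problems
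belongs to the work described in \cite{XW}, although our argument needs only the
basic theory of capacity.

Section~\ref{s:pot} attaches a potential to each subset of $\R^n$, and
Section~\ref{s:aux} derives two geometric inequalities from it.
Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and Section~\ref{s:end}
discusses what is left open. Throughout, $X_\delta$ is the open
$\delta$-neighborhood of $X\subset\R^n$, and $\M$ is the uncentered maximal
operator over cubes. We fix a smooth even probability density $\varphi$ on $\R^n$,
supported in the unit ball and positive at the origin, and write
$\varphi_r=r^{-n}\varphi(\cdot/r)$.

\section{Quaternionic lines and associated potentials}\label{s:pot}

We first recall the facts that we need from quaternionic pluripotential theory.
We then construct the function on which both results of Section~\ref{s:aux} rest.

\subsection{Plurisubharmonic functions on $\mathbb H^n$}
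Write a point of $\mathbb H^n$ as $q=z+\mathbf jw$, and identify it with
$(z,w)\in\CC^n\times\CC^n$. We put $z=x+iy$ with $x,y\in\R^n$. The right
quaternionic line through $q$ with direction $(\alpha,\beta)$ consists of the
points
\[
(z,w)+\zeta(\alpha,\beta)+\eta(-\bar\beta,\bar\alpha),\qquad(\zeta,\eta)\in\CC^2.
\]
For the direction $(v,0)$ with $v\in\R^n$, these are the points
$(z+\zeta v,w+\eta v)$.

Following Alesker \cite{Ale}, an upper semicontinuous function is
\emph{quaternionic plurisubharmonic}, or \emph{qpsh}, if it is subharmonic in
$(\zeta,\eta)\in\R^4$ on every such line. It is then subharmonic on $\R^{4n}$. For
smooth $u$, with Levi form $\mathcal Lu$ on $\CC^{2n}$, the condition reads
\begin{equation}\label{e:hess}
\mathcal Hu(\alpha,\beta)\coloneqq
\mathcal Lu(\alpha,\beta)+\mathcal Lu(-\bar\beta,\bar\alpha)\ge0 .
\end{equation}
As a quadratic form on $\R^{4n}$, $\mathcal Hu$ has eigenvalues
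$\lambda_1,\dots,\lambda_n$, each repeated four times. The Monge--Amp\`ere measure
is $\MA(u)=\lambda_1\cdots\lambda_n\dd q$. Up to normalization, its density is the
Moore determinant of the quaternionic Hessian. Wan and Wang \cite{WW} extended
$\MA$ to bounded qpsh functions, for which it is a positive measure. The capacity
of a Borel subset $\Sigma$ of a ball $\BB$ is
\[
\capa(\Sigma,\BB)\coloneqq
\sup\Big\{\int_\Sigma\MA(u):\ u\text{ qpsh on }\BB,\ -1\le u\le0\Big\}.
\]
By its definition, capacity is subadditive in $\Sigma$, decreases when $\BB$
grows, and is multiplied by $r^{2n}$ when both sets are dilated by $r$.

\begin{proposition}[\cite{WW,WZ,Wan}]\label{p:facts}
Let $u,u'$ be bounded qpsh functions on a ball $\BB$.
\begin{enumerate}
\item[(i)] The operator $\MA$ is of divergence form. In particular, if $u=u'$ near
$\partial\BB$, then $\MA(u)$ and $\MA(u')$ have the same total mass.
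\item[(ii)] If $\liminf(u-u')\ge0$ at $\partial\BB$, then
$\int_{\{u<u'\}}\MA(u')\le\int_{\{u<u'\}}\MA(u)$.
\item[(iii)] Let $\Sigma\subset\BB$ be compact. Let $h_\Sigma$ be the upper
semicontinuous regularization of the supremum of all nonpositive qpsh functions
that are at most $-1$ on $\Sigma$. Then $h_\Sigma$ is qpsh, takes values in
$[-1,0]$, equals $-1$ in the interior of $\Sigma$, and
$\int_\BB\MA(h_\Sigma)=\capa(\Sigma,\BB)$.
\end{enumerate}
\end{proposition}

Let $h$ be bounded, qpsh, and tend to $0$ at $\partial\BB$. If $u$ is a competitor
in the definition of capacity and $s>0$, then $\{h<-s\}\subset\{h<su\}$. Hence
(ii) gives
\begin{equation}\label{e:sublevel}
\capa(\{h<-s\},\BB)\le s^{-n}\int_\BB\MA(h).
\end{equation}

\subsection{The potential of a subset of $\R^n$}
From now on $\BB=\{|q|<100\}$. In this section and the next, constants depend only
on $n$ and on the Lebesgue exponent, when there is one.

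\begin{lemma}\label{l:pot}
Let $L\ge2$, $\delta=e^{-L}$, $1\le a\le L$, $0<s<1$ and $X\subset\{|x|\le2\}$.
There is a smooth qpsh function $h:\BB\to[-1,0]$ that equals $-1$ on
\[
\Sigma\coloneqq\{x\in X_\delta,\ |y|\le2,\ |w|\le e^{-a}\delta\}
\]
and satisfies, for $\delta^3\le r\le1$,
\begin{equation}\label{e:energy}
r^{-2n}\int_{\{h<-s,\ |w|\le r\}}\big(1+Lr^2|\nabla h|^2\big)\dd q
\lesssim\Big(\frac L{as}\Big)^n|X_\delta| .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\Pi=\{|z|\le1,\ |w|\le e^{-a}\}$ satisfies
\begin{equation}\label{e:local}
\capa(\Pi,\{|q|<5\})\lesssim a^{-n}.
\end{equation}
Let $\varrho=(|w|^2+e^{-2a})^{1/2}$. Let $\chi(z)\ge0$ be smooth, equal to $1$ for
$|z|\le1$ and to $0$ for $|z|\ge2$. By \eqref{e:hess} we have
$\mathcal H\log\varrho\ge0$ and $\mathcal H\varrho\ge(4\varrho)^{-1}\mathrm{Id}$.
Also $|\log\varrho|+|\nabla\log\varrho|\lesssim\varrho^{-1}$ for $|q|\le5$.
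Therefore $u=\chi\log\varrho+C\varrho$ is qpsh on that ball if $C$ is large.

For $3\le|q|\le5$ either $\chi=0$ or $|w|\ge2$, so $|u|\le C'$ there. Put
\[
\phi=\begin{cases}
u-C'-1,&|q|\le4,\\
\max\{u-C'-1,\ (2C'+1)(|q|^2-25)\},&3\le|q|<5 .
\end{cases}
\]
The two formulas agree where both apply, so $\phi$ is qpsh. Near the boundary it
equals $(2C'+1)(|q|^2-25)$, so its total mass is $O(1)$ by
Proposition~\ref{p:facts}(i). By the maximum principle $\phi\le-1$ for $|q|\le4$,
and $\phi\le-a+O(1)$ on $\Pi$. Thus $\phi<-ca$ on $\Pi$, and \eqref{e:local}
follows from \eqref{e:sublevel}.

The compact set
$\Sigma'=\{x\in\overline{X_{2\delta}},\ |y|\le3,\ |w|\le2e^{-a}\delta\}$ is covered
by $O(\delta^{-2n}|X_\delta|)$ translates of $2\delta\Pi$. Hence
$\capa(\Sigma',\BB)\lesssim a^{-n}|X_\delta|$. Since
$|q|^2-10^4\le h_{\Sigma'}\le0$, the function $h_{\Sigma'}$ tends to $0$ at
$\partial\BB$, and it stays qpsh when extended by $|q|^2-10^4$ outside $\BB$.
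Mollify it radially at a small enough scale. The result $\tilde h$ is smooth and
qpsh, equals $-1$ on $\Sigma$, and satisfies $h_{\Sigma'}\le\tilde h\le s/2$ on
$\BB$. Set $h=(\tilde h-s/2)/(1+s/2)$. Then
$\{h<-s\}\subset\{h_{\Sigma'}<-s/2\}$, so
\begin{equation}\label{e:caph}
\capa(\{h<-s\},\BB)\lesssim(as)^{-n}|X_\delta| .
\end{equation}

We test this capacity with the qpsh function
\[
u=\frac{(1+h)^2-1}2+\frac1{24L}\log\frac{|w|^2+r^2}{10^5},
\]
which takes values in $[-1,0]$ on $\BB$. For $|w|\le r$ the second term makes every
eigenvalue of $\mathcal Hu$ at least $c/(Lr^2)$. Evaluating $\mathcal Hu$ in the
direction of $\nabla h$ shows that the largest eigenvalue is also at least
$|\nabla h|^2/4$. Thus the density of $\MA(u)$ is
$\gtrsim(Lr^2)^{-n}(1+Lr^2|\nabla h|^2)$ there, and \eqref{e:caph} gives
\eqref{e:energy}.
\end{proof}

\section{Two auxiliary inequalities}\label{s:aux}

We now restrict the potential to quaternionic lines with real directions. Its size
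on these lines gives a Nikodym type estimate. Its slow variation along them gives
the joints inequality.

\subsection{Logarithmic averages along lines}
The next proposition contains a polylogarithmic Nikodym bound, which is known
\cite{Lu}. We need the form below because it has no loss in $L$ when $\lambda$ is
proportional to $L$.

\begin{proposition}\label{p:log}
Let $X\subset\R^n$ be a Borel set, $\delta,\lambda>0$ and $L\ge2$. Then
\[
\Big|\Big\{x:\ \sup_{v\in\mathbb S^{n-1}}\int_{|t|\le e^L\delta}
\frac{\one_X(x+tv)}{|t|+\delta}\dd t>\lambda\Big\}\Big|
\lesssim\Big(\frac L\lambda\Big)^n|X_\delta| .
\]
\end{proposition}

\begin{proof}
By scaling and localization we may assume that $\delta=e^{-L}$ and
$X\subset\{|x|\le2\}$, and consider only $|x|\le1$. We may also assume
$\lambda\lesssim L$, as otherwise the set is empty. Take $h$ from
Lemma~\ref{l:pot} with $a=L$ and $s=c\lambda/L$, and put $r=\delta^2/2$.

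Let $x$ be in the level set, with direction $v$, and let $|y|\le1$, $|w|\le r$. The
function $k(\zeta,\eta)=h(x+iy+\zeta v,w+\eta v)$ is subharmonic and nonpositive on
the ball of radius $4$ in $\CC^2$. Let $\sigma$ be the product of area measure on
\[
\{\zeta=t+it':\ |t|,|t'|\le1,\ x+tv\in X\}
\]
with normalized arclength on $|\eta|=r$. Then $k=-1$ on the support of $\sigma$.

The Green function of the ball is at most a constant times the inverse square of
the distance, and is comparable to it on the ball of radius $2$. Integrating first
in $\zeta$, we see that the Green potential $U$ of $\sigma$ satisfies
\[
\sup U\lesssim\log\frac1r\lesssim L,\qquad
U(0)\gtrsim\int_{-1}^1\frac{\one_X(x+tv)}{|t|+r}\dd t>\lambda .
\]
The maximum principle gives $k\le-U/\sup U$. Hence $h(x+iy,w)<-s$ if $c$ is small.
The claim follows from \eqref{e:energy}.
\end{proof}

\begin{corollary}\label{c:tubes}
For $\Lambda\ge10$ let
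$\mathcal N_\Lambda f=\sup_{v\in\mathbb S^{n-1},\,r>0}
\M_{v,r}(\varphi_{r/\Lambda}*|f|)$.
If $n<p<\infty$, then $\|\mathcal N_\Lambda\|_{L^p}\lesssim(\log\Lambda)^2$.
\end{corollary}

\begin{proof}
Let $\mathcal N^r$ be the same operator with $r$ fixed, and let
$\delta=r/\Lambda$. The function $\varphi_\delta*|f|$ is dominated by a function of
norm $O(\|f\|_p)$ that is constant on the cubes of a $\delta$-grid. For unions of
such cubes $|X_\delta|\lesssim|X|$, so Proposition~\ref{p:log} is a restricted weak
type $(n,n)$ bound on these functions. Interpolation with $L^\infty$ gives
$\|\mathcal N^r\|_{L^p}\lesssim\log\Lambda$.

For $f\ge0$ put $f_r=(\varphi_{r/\Lambda}-\varphi_r)*f$. Enlarging $r$ by a bounded
factor, we get
\[
\mathcal N_\Lambda f\lesssim\sup_{r\in2^\Z}\mathcal N^r(\varphi_{r/\Lambda}*f)
\lesssim\M f+\sup_{r\in2^\Z}\mathcal N^rf_r .
\]
Finally $\sum_{r\in2^\Z}\|f_r\|_p^p\lesssim\log\Lambda\,\|f\|_p^p$, by
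interpolation between Plancherel's theorem and the trivial $L^\infty$ bound.
\end{proof}

\subsection{Joints of long tubes}
The following statement says that at most points of a set of small density, the
directions along which the set is dense cannot span $\R^n$. It is phrased through
auxiliary functions $S_v$, as in \cite{Guth,CV}.

\begin{proposition}\label{p:joints}
Let $1\le\log L\le W\le L$, $1\le A\le L$ and $\delta,\gamma>0$. Let $X\subset\R^n$
be a Borel set with $|X\cap B|\le\gamma|B|$ for every ball $B$ of radius
$e^W\delta$. There are a set $Y\subset X$ and functions $S_v\ge0$ on $\R^n$,
$v\in\mathbb S^{n-1}$, such that
\begin{enumerate}
\item[(i)] $\M_{v,e^L\delta}S_v\lesssim W/A$ everywhere;
\item[(ii)] $S_{v_1}+\dots+S_{v_n}\ge1$ on $X\setminus Y$ whenever
$|\det(v_1,\dots,v_n)|\ge e^{-W}$;
\item[(iii)] $|Y|\lesssim A^n(\gamma+W^2/L)\,|X_\delta|$.
\end{enumerate}
\end{proposition}

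\begin{proof}
Rescale so that $\delta=e^{-L}$. We can treat the cubes of a grid of diameter $1$
separately, since a segment of length $2$ meets $O(1)$ of them. So assume that
$X\subset\{|x|\le1\}$. It suffices to define $S_v$ on this ball. Put
$\Theta=e^{C_0W}$, with $C_0$ a large constant. We may assume $\Theta\le e^L$, as
otherwise $Y=X$ and $S_v=0$ will do.

Take $h$ from Lemma~\ref{l:pot} with $a=L/A$ and $s=1/2$. For a function $F$ on
$\BB$ write
\[
\bar F(x,w)=\iint F(x-x'+iy,w)\,\varphi_\delta(x')\varphi(y)\dd x'\dd y .
\]
Thus $\bar h(x,w)=-1$ for $x\in X$ and $|w|\le e^{-a}\delta$. Average
\eqref{e:hess} in the directions $(0,\beta)$, and move the $z$-derivatives onto the
bump functions. This shows that
\[
\psi(x,w)\coloneqq\bar h(x,w)+C\delta^{-2}|w|^2
\]
is plurisubharmonic in $w\in\CC^n$ in the usual sense, for each $x$. Doing the same
in the direction $(v,0)$, and moving only the $y$-derivatives, gives
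\begin{equation}\label{e:line}
(\partial_t^2+\Delta_\eta)\,\bar h(x+tv,w+\eta v)\ge-C .
\end{equation}

Let $r_j=2^{-j}\Theta^{-2}\delta$ for $0\le j\le J=\lceil2a\rceil$, so that
$r_0\ge\delta^3$ and $2r_J\le e^{-a}\delta$. Define
\[
\mu_{v,j}(x,r)=\max_{|w|\le r_j,\ |\eta|=r}\psi(x,w+\eta v),\qquad
e_{v,j}(x)=\mu_{v,j}(x,\Theta r_j)-\mu_{v,j}(x,r_j).
\]
By the maximum principle $\mu_{v,j}$ increases with $r$, so $e_{v,j}\ge0$. We set
\[
S_v=8\sum_{j=0}^Je_{v,j},\qquad
Y=\{x\in X:\ \bar h(x,w)\le-3/4\text{ for all }|w|\le r_0\}.
\]

\emph{Proof of} (i). Let $\tilde\mu$ be defined like $\mu_{v,j}$, with $\bar h$ in
place of $\psi$. For $r\le\Theta r_j$ the two differ by $O(\Theta^{-2})=O(1/L)$.
The function $(t,\eta)\mapsto\tilde\mu(x+tv,|\eta|)$ is continuous and is a
supremum of functions satisfying \eqref{e:line}. So it satisfies \eqref{e:line} in
the sense of distributions. Fix $|x|\le2$ and a smooth $\chi\ge\one_{[-1,1]}$
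supported in $[-2,2]$. If $C'$ is large, then
\[
\Phi(|\eta|)=\int\chi(t)\,\tilde\mu(x+tv,|\eta|)\dd t+C'|\eta|^2
\]
is subharmonic in $\eta$ and is $O(1)$ for $|\eta|\le1$. Hence $\Phi(r)$ is convex
in $\log r$, and
\[
\Phi(\Theta r_j)-\Phi(r_j)\le
\frac{\log\Theta}{\log(1/(\Theta r_j))}\big(\Phi(1)-\Phi(\Theta r_j)\big)
\lesssim\frac WL .
\]
Therefore $\int_{-1}^1e_{v,j}(x+tv)\dd t\lesssim W/L$. Summing over the $O(L/A)$
values of $j$ gives (i).

\emph{Proof of} (ii). This is an analytic version of the inequality between orders
of vanishing at a joint used by Zhang \cite{Zhang}. Fix $x\in X$ and write
$\mu(r)=\max_{|w|\le r}\psi(x,w)$. In the coordinates $w=\sum_i\eta_iv_i$, the
maximum of $\psi(x,\cdot)$ over a polydisc centered at $0$ is a convex function of
the logarithms of the radii. On the polydisc with $i$th radius $\Theta r_j$ and all
other radii $r_j/n$, this maximum is at most
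\[
\mu_{v_i,j}(x,\Theta r_j)\le\mu(2r_j)+e_{v_i,j}(x).
\]
The geometric mean of these $n$ polydiscs has all radii at least
$\Theta^{1/n}r_j/n$. By Cramer's rule $|\eta_i|\le e^W|w|$, so it contains the ball
$|w|\le4r_j$ if $C_0$ is large. Thus
\[
\mu(4r_j)\le\mu(2r_j)+\sum_{i=1}^ne_{v_i,j}(x).
\]
These inequalities telescope, and $\mu(2r_J)\le-1+4C\Theta^{-4}\le-7/8$. We obtain
$\mu(4r_0)\le-\frac78+\frac18\sum_iS_{v_i}(x)$. If $x\notin Y$, the left side
exceeds $-3/4$, which proves (ii).

\emph{Proof of} (iii). Let $F=(-h-\frac12)_+$, $G=\bar F$ and
$\mathcal C=A^n|X_\delta|$. By \eqref{e:energy} and Jensen's inequality,
\[
r^{-2n}\int_{|x|\le2,\ |w|\le r}\big(G^2+Lr^2|\nabla G|^2\big)\dd x\dd w
\lesssim\mathcal C,\qquad r_0\le r\le1 .
\]
Let $G_r(x)$ be the mean of $G$ over $\{|x'-x|\le r,\ |w|\le r\}$, and put
$R=e^W\delta$. The last display, the Cauchy--Schwarz inequality and the density
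hypothesis give
\[
\|r\partial_rG_r\|_{L^2(X)}^2\lesssim\mathcal C/L,\qquad
\|G_R\|_{L^2(X)}^2\lesssim\gamma\,\mathcal C .
\]
Since $\log(R/r_0)\lesssim W$, it follows that
$\|G_{r_0}\|_{L^2(X)}^2\lesssim(\gamma+W^2/L)\,\mathcal C$. If $x\in Y$, then
$G(x,w)\ge1/4$ for $|w|\le r_0$. As $|\nabla_xG|\lesssim1/\delta$ and
$r_0=\Theta^{-2}\delta$, we have $G_{r_0}(x)\ge1/8$. This proves (iii).
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

We argue by induction on $n\ge2$. Suppose that the theorem fails for some $p$ and
$\eps$. Then there is a sequence of sets violating it with $C=1,2,\dots$. Both
operators have norm $O(N)$ on every $L^p$, $1<p<\infty$. So along this sequence
\begin{equation}\label{e:seq}
N\to\infty,\qquad W\coloneqq\log\frac N{\Delta(\Omega)}=N^{o(1)}.
\end{equation}
We fix a sequence satisfying \eqref{e:seq}, and write $U\lessapprox V$ if
$U\le N^{o(1)}V$ along it, uniformly in all functions and sets involved. We have to
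show that both norms are $\lessapprox N^{\nu(p)}$. By interpolation with the bound
$O(N)$ at exponents close to $1$, it suffices to do so for $n<p<\infty$.

If $V$ is a proper subspace of $\R^n$, then $\M_{\Omega\cap V}$ acts separately on
the translates of $V$, and $\Delta(\Omega\cap V)\ge\Delta(\Omega)$. The induction
hypothesis, or the Hardy--Littlewood theorem if $\dim V=1$, therefore gives
\begin{equation}\label{e:ind}
\|\M_{\Omega\cap V}\|_{L^s(\R^n)}\lessapprox1,\qquad n\le s<\infty .
\end{equation}

\subsection{The splitting into narrow and broad parts}
Fix $n<p<\infty$. We use the averages
\[
P_{v,r}f(x)=\frac1{2r}\int_\R f(x+tv)e^{-|t|/r}\dd t .
\]
Given finitely many nonnegative Borel functions $g_{v,r}\in L^{p'}$, indexed by
$v\in\Omega$ and $r>0$, put
\[
g=\sum_{v,r}g_{v,r},\qquad\rho_v=\sum_rP_{v,r}g_{v,r},\qquad\rho=\sum_v\rho_v .
\]
Let $[f]=\sup_E|E|^{-1/p}\int_E|f|$ be the norm of weak $L^{p'}$. Our aim is the
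estimate
\begin{equation}\label{e:aim}
[\rho]\lessapprox\|g\|_{p'} .
\end{equation}
By linearization and duality, it gives
$\|\M_\Omega\one_E\|_p\lessapprox|E|^{1/p}$.

For $0\le d\le n-1$ define
\[
\rho^{(d)}=\max_{\dim V=d}\ \sum_{v\in\Omega\cap V}\rho_v ,
\]
so that $\rho^{(0)}=0$. There are only $O(N^n)$ different sets $\Omega\cap V$. The
next two propositions deal with the narrow and the broad points respectively.

\begin{proposition}\label{p:narrow}
There is $C=C(n,p)$ such that, uniformly in $A\ge2$,
\[
[\rho^{(n-1)}]\lessapprox A^C\|g\|_{p'}+A^{-1}[\rho].
\]
\end{proposition}

\begin{proposition}\label{p:broad}
We have $[\rho]\lessapprox[\rho^{(n-1)}]+\|g\|_{p'}$.
\end{proposition}

\subsubsection*{The narrow part}
We prove Proposition~\ref{p:narrow}. Let $1\le d\le n-1$ and $0<|E|<\infty$.
Partition $E$ into finitely many sets $E_V$, with $\dim V=d$, so that $V$ attains
the maximum in $\rho^{(d)}$ on $E_V$. Put
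\[
E_V^*=\Big\{\M_{\Omega\cap V}\one_{E_V}\ge\frac1{2A}\Big\},\qquad
E^*=\bigcup_VE_V^* .
\]
By \eqref{e:ind}, $\sum_V|E_V^*|\lessapprox A^n|E|$. Let $D_v$ be the set of points
that lie in $E_V^*$ for two different subspaces $V$ containing $v$. We claim that
on every segment $I$ parallel to $v$, with $|\cdot|$ denoting length,
\begin{equation}\label{e:switch}
\sum_{V\ni v}|E_V\cap I|\le
A\max_{V\ni v}|E_V\cap I|+\frac4A|E^*\cap I|+2|D_v\cap I| .
\end{equation}

At most $A$ of the sets $E_V$ have density larger than $1/A$ in $I$, and the first
term accounts for them. For each of the others, take the maximal dyadic
subintervals $J$ of $I$ in which its density exceeds $1/A$. These cover almost all
of $E_V\cap I$ and lie in $E_V^*$, and the density in each is at most $2/A$. The
intervals with $|J\cap D_v|>|J|/2$, for all $V$ together, have union of length at
most $2|D_v\cap I|$. As the $E_V$ are disjoint, the third term accounts for them.
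The remaining intervals satisfy $|E_V\cap J|\le\frac4A|J\setminus D_v|$, and the
sets $J\setminus D_v$ are disjoint subsets of $E^*\cap I$. This proves
\eqref{e:switch}.

The operator $P_{v,r}$ is symmetric and is an average of means over centered
segments. Hence \eqref{e:switch} gives
\[
\int_E\rho^{(d)}\le A\int g\,\max_V\M_{\Omega\cap V}\one_{E_V}
+\frac4A\int_{E^*}\rho+2\sum_v\int_{D_v}\rho_v .
\]
In the first term, bound the maximum by an $\ell^p$ sum and use \eqref{e:ind}. This
term is then $\lessapprox A\|g\|_{p'}|E|^{1/p}$. The second is
$\lessapprox A^{n/p-1}[\rho]\,|E|^{1/p}$.

For the third term, the points that lie in more than $A^{2n}$ of the sets $E_V^*$
have total measure $\lessapprox A^{-n}|E|$. At any other point $x$, the directions
$v$ with $x\in D_v$ lie in at most $A^{4n}$ intersections $V\cap V'$, each of
dimension less than $d$. There
$\sum_v\one_{D_v}\rho_v\le A^{4n}\rho^{(d-1)}\one_{E^*}$. Altogether, with
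$c=\min\{n/p,1-n/p\}>0$,
\[
[\rho^{(d)}]\lessapprox A\|g\|_{p'}+A^{-c}[\rho]+A^{4n+1}[\rho^{(d-1)}].
\]
Suppose that the inequality of Proposition~\ref{p:narrow} holds for $\rho^{(d-1)}$.
Apply it with $A^{4n+2}$ in place of $A$, insert the result above, and then replace
$A$ by $A^{1/c}$. This gives the inequality for $\rho^{(d)}$. Since $\rho^{(0)}=0$,
the proposition follows. \qed

\subsubsection*{The broad part}
Suppose that Proposition~\ref{p:broad} fails. After passing to a subsequence, there
are $0<\kappa<1$ and, for each $N$, functions $g_{v,r}$ such that
\begin{equation}\label{e:contra}
[\rho]=1,\qquad[\rho^{(n-1)}]+\|g\|_{p'}\le\Gamma^{-1},\qquad
\Gamma\coloneqq N^\kappa .
\end{equation}
Choose a Borel set $E$ of positive finite measure with
$\int_E\rho\ge\frac12|E|^{1/p}$. By an $L^{p'}$-normalized dilation we may assume
$|E|=1$.

Fix an even integer $I\ge48/\kappa$, and put $C_1=(n+1)/(p-n)$ and
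$C_2=n(C_1+1)+3$. Define
\[
K_{I+1}=\Gamma^{1/10},\qquad K_i=K_{i+1}^{1/C_2}\quad(0\le i\le I),\qquad
\Lambda=\exp(K_{I+1}).
\]
Each $K_i$ is a fixed positive power of $N$. Constants may now depend on $\kappa$,
and we call a quantity \emph{negligible} if it is $O(N^{-c})$ for some $c>0$.

We shall find scales at which $E$ satisfies the hypothesis of
Proposition~\ref{p:joints} and is also fairly dense along the segments. The
proposition will then force most points to be narrow, contrary to
\eqref{e:contra}.

\smallskip\emph{Step 1: stopping cubes.}
Let $\mathcal Q_i$ be the family of maximal dyadic cubes in which $E$ has density
larger than $1/K_i$, and let $E_i$ be their union. Then $|E_i|\le K_i$, and $E$ has
density at most $2^n/K_i$ in each of these cubes. Almost every $x\in E$ lies in
cubes $Q_0(x)\subset\dots\subset Q_I(x)$ with $Q_i(x)\in\mathcal Q_i$. We write
$\ell(Q)$ for the side length, and define
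\[
b_v(Q)=\inf_Q\M\M\rho_v,\qquad b(Q)=\sum_vb_v(Q),\qquad
b^*(Q)=\max_{\dim V=n-1}\sum_{v\in\Omega\cap V}b_v(Q).
\]
The number $b_v(Q)$ decreases as $Q$ grows. It dominates the means of $\rho_v$ and
of $\M\rho_v$ over any cube containing $Q$.

The operator $\M$ is bounded on $L^{p',\infty}(\ell^t(\ell^s))$ for
$1<s,t<\infty$. This form of the Fefferman--Stein inequality \cite{FS} follows by
extrapolation \cite{GR} and interpolation. Take $s$ close to $1$ and $t$ large. As
there are $N$ directions and $O(N^n)$ sets $\Omega\cap V$, \eqref{e:contra} gives
\begin{equation}\label{e:b}
\sum_{Q\in\mathcal Q_i}|Q|\,b(Q)\lessapprox K_i^{1/p},\qquad
\sum_{Q\in\mathcal Q_i}|Q|\,b^*(Q)\lessapprox\Gamma^{-1}K_i^{1/p}.
\end{equation}
For $Q\in\mathcal Q_{i+1}$ we have
$|E_i\cap Q|\le K_i|E\cap Q|\lesssim K_iK_{i+1}^{-1}|Q|$. Since $C_2>5$ and $p'<2$,
it follows that
\begin{equation}\label{e:low}
\sum_{Q\in\mathcal Q_{i+1}}|E_i\cap Q|\,b(Q)
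\lessapprox K_iK_{i+1}^{-1/p'}\le K_i^{-3/2}.
\end{equation}

\smallskip\emph{Step 2: removing the short segments.}
Let $\rho_v^R=\sum_{r\ge R}P_{v,r}g_{v,r}$. The choice of kernel gives
\begin{equation}\label{e:harnack}
\rho_v^R(x+tv)\le e^{|t|/R}\rho_v^R(x),
\end{equation}
and the same then holds for $\M\rho_v^R$. Let $\omega$ be the measure on
$E\times\Omega$ whose density at $(x,v)$ is $\rho_v^{\Lambda\ell(Q_I(x))}(x)$.

The indicator of the union of the cubes $Q\in\mathcal Q_I$ with
$\ell(Q)>r/\Lambda$ is $\lesssim\varphi_{r/\Lambda}*\one_{E_I}$. Hence, by
Corollary~\ref{c:tubes},
\[
\int_E\rho-\omega(E\times\Omega)\lesssim
\sum_{j\ge0}2^{-j}\int g\,\mathcal N_{2^j\Lambda}\one_{E_I}
\lesssim\Gamma^{-1}K_{I+1}^2K_I .
\]
This is negligible, so $\omega$ has mass at least $1/3$ for large $N$.

The pairs $(x,v)$ with $b_v(Q_I(x))<N^{-2}$ have mass at most $K_I/N$. Those with
$b_v(Q_0(x))>N$ have mass at most $|\{\M\M\rho>N\}|^{1/p}$. Both are negligible, and
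we discard these pairs. The others satisfy
\begin{equation}\label{e:range}
N^{-2}\le b_v(Q_I(x))\le\dots\le b_v(Q_0(x))\le N .
\end{equation}
Since $N^{6/I}\le\Gamma^{1/8}$, we can fix an even $i\le I-2$ and keep a set of
pairs of mass $\gtrsim1$ on which
\begin{equation}\label{e:stable}
b_v(Q_i(x))\le\Gamma^{1/8}\,b_v(Q_{i+2}(x)).
\end{equation}

\smallskip\emph{Step 3: the density of $E$ drops quickly.}
We claim that the pairs which satisfy \eqref{e:stable} but not
\begin{equation}\label{e:fast}
\ell(Q_{i+2}(x))\le e^W\ell(Q_{i+1}(x))
\end{equation}
have negligible mass. We use a splitting into high and low frequencies, as in the
$L^2$ theory \cite{NSW,Kim}.

Fix $Q\in\mathcal Q_{i+2}$, and put $R=\ell(Q)$ and $r=e^{-W}R$. Let $\pi_v$ be the
orthogonal projection onto the hyperplane through the center of $Q$ with normal
$v$. Set
\[
\psi_v=\min\big\{(\M\rho_v^R)\circ\pi_v,\ \Gamma^{1/8}b_v(Q)\big\},\qquad
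\Psi=\chi\sum_v\psi_v .
\]
Here $\chi\ge\one_Q$ is a Schwartz function adapted to $Q$, with Fourier support in
$|\xi|\le1/R$. By \eqref{e:harnack}, $\psi_v\lesssim\M\rho_v$ on $3Q$. Also, on a
cube of $\mathcal Q_i$ inside $Q$ for which \eqref{e:stable} holds, $\psi_v$ is at
least a constant times the mean of $\rho_v^R$ over that cube. So the pairs in
question with $x\in Q$ have mass $\lesssim\int_U\Psi$, where $U$ is the part of
$E_i\cap Q$ covered by cubes of $\mathcal Q_{i+1}$ of side less than $r$.

On such a cube $\tilde Q\in\mathcal Q_{i+1}$ we have
$\varphi_r*\Psi\lesssim b(\tilde Q)$. By \eqref{e:low}, the sum over $Q$ of
$\int_U\varphi_r*\Psi$ is negligible.

The function $\psi_v$ is constant in the direction $v$, so $\chi\psi_v$ has Fourier
support in the slab $|\xi\cdot v|\le1/R$. If $R|\xi|>n/\Delta(\Omega)$, any $n$
directions whose slabs contain $\xi$ have determinant of modulus less than
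$\Delta(\Omega)$, hence zero. So all such directions lie in one hyperplane. If
$R|\xi|\le n/\Delta(\Omega)$, then $|1-\widehat\varphi(r\xi)|\lesssim1/N$ by the
definition of $W$. In both cases
\[
|1-\widehat\varphi(r\xi)|^2\sum_{v:\,|\xi\cdot v|\le1/R}b_v(Q)\lesssim b^*(Q).
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|\Psi-\varphi_r*\Psi\|_2^2\lesssim
b^*(Q)\sum_{v:\,b_v(Q)>0}\frac{\|\chi\psi_v\|_2^2}{b_v(Q)}
\lesssim\Gamma^{1/4}\,b^*(Q)\,b(Q)\,|Q| .
\]
Now \eqref{e:b} shows that the sum over $Q$ of $\int_Q|\Psi-\varphi_r*\Psi|$ is
$\lessapprox\Gamma^{1/8-1/2}K_I$, which is negligible. This proves the claim.

\smallskip\emph{Step 4: separating the scales.}
From now on write $K,K',Q(x),Q'(x)$ for $K_{i+1},K_{i+2},Q_{i+1}(x),Q_{i+2}(x)$.
For $k\in\Z$ let $\delta_k=e^{kW}$. Let $X^k$ be the set of $x\in E$ that satisfy
\eqref{e:fast} and $\delta_k\le\ell(Q(x))<\delta_{k+1}$. For $x\in X^k$ the ball of
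radius $\delta_k$ about $x$ lies in $3Q(x)$, and $\ell(Q'(x))<\delta_{k+2}$.
Therefore
\begin{equation}\label{e:Xk}
\sum_k|(X^k)_{\delta_k}|\lesssim K,\qquad
|X^k\cap B|\lesssim\frac{|B|}{K'}\quad
\text{for balls $B$ of radius }e^{2W}\delta_k .
\end{equation}

Put $\rho_{k,v}=\rho_v^{\Lambda\delta_k}$. This dominates the density of $\omega$
on $X^k\times\{v\}$. Discard the pairs with $x\in X^k$ for which the mean of
$\rho_{k,v}$ over $Q(x)$ is at most $Kb_v(Q'(x))$. By \eqref{e:low} their total
mass is $\lessapprox K^{-1/2}$. Let $\mathcal S$ be the set of pairs that remain
and satisfy \eqref{e:fast}. Thus $\omega(\mathcal S)\gtrsim1$. Write
$\mathcal S_{k,v}=\{x\in X^k:(x,v)\in\mathcal S\}$.

We claim that any measurable sets
$Z_{k,v}\subset\mathcal S_{k,v}+[-\Lambda\delta_k,\Lambda\delta_k]v$ satisfy
\begin{equation}\label{e:overlap}
\sum_{k,v}\int_{Z_{k,v}}\rho_{k,v}\lesssim\Big|\bigcup_{k,v}Z_{k,v}\Big|^{1/p}.
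\end{equation}
Since $[\rho]=1$, it is enough to show that for fixed $v$ these sets have bounded
overlap. Suppose that $x\in\mathcal S_{k,v}$ and $x+tv\in\mathcal S_{k',v}$, with
$k'\le k-2$ and $|t|\le2\Lambda\delta_k$. The triple of the cube $Q(x)+tv$ contains
$Q'(x+tv)$. So by \eqref{e:harnack},
\[
b_v(Q'(x+tv))\gtrsim\frac1{|Q(x)|}\int_{Q(x)}\rho_{k,v}\ge K\,b_v(Q'(x)).
\]
In view of \eqref{e:range}, a point lies in $Z_{k,v}$ for only
$O(\log N/\log K)=O(1)$ values of $k$. This proves \eqref{e:overlap}.

We also record a covering fact. Let $Z$ be a measurable union of open segments
parallel to $v$, each of length at most $2\Lambda\delta_k$. If $f\ge0$ has mean at
most $\tau$ on each of them, then
\begin{equation}\label{e:cover}
\int_Zf\rho_{k,v}\lesssim\tau\int_Z\rho_{k,v}.
\end{equation}
Indeed, on each line any compact part of $Z$ has a subcover of overlap two, and
$\rho_{k,v}$ is comparable to a constant on each segment by \eqref{e:harnack}.

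\smallskip\emph{Step 5: density along the segments.}
Fix an integer $J$, independent of $N$, with $K^J\ge N^2$. For $0\le j\le J$ put
$L_j=2^jK_I$, so that $e^{L_j}\le\Lambda$ for large $N$. For
$x\in\mathcal S_{k,v}$ let
\[
\theta_j(x,v)=\inf\{\M_{v,r}\one_{X^k}(x):\ 0<r\le e^{L_j}\delta_k\}.
\]
For almost every pair, these means are continuous in $r$ and tend to $1$ as
$r\to0$. So if $\theta_J<N^{-2}$, then $x$ is the center of a segment of length at
most $2\Lambda\delta_k$ in which $X^k$ has density exactly $N^{-2}$. All such
segments lie in $\{\M_\Omega\one_E\ge N^{-2}/2\}$. This set has measure $O(N^3)$,
by the weak type $(1,1)$ bound for each $\M_v$. By \eqref{e:cover} and
\eqref{e:overlap}, the pairs with $\theta_J<N^{-2}$ have mass $O(N^{-2+3/p})$,
which is negligible.

Every other pair satisfies $\theta_{j+1}\ge\theta_j/K$ for some $j<J$. By
pigeonholing there are $j<J$, $\tau>0$ and $\mathcal S'\subset\mathcal S$ such that
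\begin{equation}\label{e:final}
\omega(\mathcal S')\gtrsim\frac1{\log N},\qquad
\theta_j<2\tau\ \text{ and }\ \theta_{j+1}\ge\frac\tau K\ \text{ on }\mathcal S'.
\end{equation}
Put $L=L_j$, define $\mathcal S'_{k,v}$ as before, and let
\[
Z_{k,v}=\mathcal S'_{k,v}+(-e^L\delta_k,e^L\delta_k)v,\qquad
\mathfrak m=\sum_{k,v}\int_{Z_{k,v}}\rho_{k,v}.
\]
The upper bound on $\theta_j$ and \eqref{e:cover} give
$\omega(\mathcal S')\lesssim\tau\mathfrak m$. Hence
$\tau^{-1}\lessapprox\mathfrak m$.

The lower bound on $\theta_{j+1}$ gives $\M_{v,r}\one_{X^k}\ge\tau/(2K)$ on
$Z_{k,v}$, for $2e^L\delta_k\le r\le e^{2L}\delta_k$. Integrating in $\mathrm dr/r$,
\[
\int_{|t|\le e^{2L}\delta_k}\frac{\one_{X^k}(x+tv)}{|t|+\delta_k}\dd t
\gtrsim\frac{L\tau}K,\qquad x\in Z_{k,v}.
\]
By Proposition~\ref{p:log} and \eqref{e:Xk}, the union of all the $Z_{k,v}$ has
measure $\lesssim K^{n+1}\tau^{-n}$. Now \eqref{e:overlap} yields
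$\mathfrak m^p\lesssim K^{n+1}\tau^{-n}\lessapprox K^{n+1}\mathfrak m^n$. As $p>n$,
we conclude that
\begin{equation}\label{e:mass}
\mathfrak m\lessapprox K^{C_1}.
\end{equation}

\smallskip\emph{Step 6: the joints inequality.}
Apply Proposition~\ref{p:joints} to each $X^k$, with $\delta=\delta_k$, with $2W$
in place of $W$, and with $A=K^{C_1+1}$ and $\gamma\sim1/K'$. The hypotheses hold
for large $N$ by \eqref{e:seq} and \eqref{e:Xk}, because $A\le K'\le L\le N$ and
$W\ge\log N$. We obtain sets $Y^k$ and functions $S_{k,v}$, and we divide the pairs
of $\mathcal S'$ into three classes.

The first class consists of the pairs with $x\in Y^k$. Since
$\sum_k|Y^k|\lessapprox A^nK/K'=K^{-2}$ and $[\rho]=1$, its mass is negligible.

The second class consists of the pairs with $x\in X^k\setminus Y^k$ and
$S_{k,v}(x)<1/n$. As $\Delta(\Omega)\ge e^{-2W}$, property (ii) shows that for each
$x$ these directions contain no basis of $\R^n$. So the mass of this class is at
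most $\int_E\rho^{(n-1)}\le\Gamma^{-1}$.

The remaining pairs have $S_{k,v}(x)\ge1/n$. By property (i), \eqref{e:cover} and
\eqref{e:mass}, their mass is at most
\[
n\sum_{k,v}\int_{Z_{k,v}}S_{k,v}\,\rho_{k,v}
\lesssim\frac WA\,\mathfrak m\lessapprox K^{-1}.
\]
Thus $\omega(\mathcal S')$ is negligible. This contradicts \eqref{e:final} and
proves Proposition~\ref{p:broad}. \qed

\subsubsection*{Conclusion of the proof}
The two propositions give $[\rho]\lessapprox A^C\|g\|_{p'}+A^{-1}[\rho]$. Let $A$
be an arbitrarily small power of $N$. Since $[\rho]<\infty$, the last term can be
absorbed, and \eqref{e:aim} follows. It holds for every $p>n$, so Marcinkiewicz
interpolation gives
\begin{equation}\label{e:max}
\|\M_\Omega\|_{L^p(\R^n)}\lessapprox1,\qquad n<p<\infty .
\end{equation}

For the singular integrals we use two classical weighted inequalities on the lines
parallel to $v$. They are due to C\'ordoba and Fefferman \cite{CF} and to Fefferman
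and Stein \cite{FS} respectively. For $1<s,t<\infty$ and $u\ge0$,
\[
\int|T_vf|^su\lesssim\int|f|^s(\M_vu^t)^{1/t},\qquad
\int(\M_vf)^tu\lesssim\int|f|^t\,\M_vu .
\]
Given $p>n$, choose $s>1$ with $p/s>n$. Let $\sigma=(p/s)'$ and $1<t^2<\sigma$. By
duality there are disjointly supported $u_v\ge0$, with $\|\sum_vu_v\|_\sigma=1$,
such that $\|T_\Omega f\|_p^s=\sum_v\int|T_vf|^su_v$. The first weighted inequality
and H\"older's inequality give
\[
\|T_\Omega f\|_p^s\lesssim N^{1-1/t^2}\,\|f\|_p^s\,
\Big\|\sum_v(\M_vu_v^t)^t\Big\|_{\sigma/t^2}^{1/t^2}.
\]
If $\phi\ge0$ has norm $1$ in $L^{(\sigma/t^2)'}$, the second one gives
\[
\sum_v\int(\M_vu_v^t)^t\phi\lesssim\int\Big(\sum_vu_v\Big)^{t^2}\M_\Omega\phi
\le\|\M_\Omega\|_{L^{(\sigma/t^2)'}} .
\]
This is $\lessapprox1$ by \eqref{e:max}, because $(\sigma/t^2)'>p/s>n$. Since $t$
may be arbitrarily close to $1$, we obtain $\|T_\Omega\|_{L^p}\lessapprox1$. The
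proof of Theorem~\ref{t:main} is complete. \qed

\section{Concluding remarks and open problems}\label{s:end}

\subsection{Arbitrary sets of directions}
The quantity $\Delta(\Omega)$ is used in Steps 3 and 6, to conclude that directions
lying very close to a hyperplane lie exactly in one. Without this, the narrow
directions only lie in a thin slab, and rescaling the slab produces another problem
in dimension $n$. We do not know how to close the induction in that case.

Separation of the directions does not remove the difficulty. Given any directions
$(1,u_j)\in\R^n$ with $|u_j|\le1$ and $1\le j\le N$, the directions
$(1,u_j,j/N)\in\R^{n+1}$ are $c/N$-separated. Testing on functions that are
constant in the last variable over a long interval shows that their maximal
operator has $L^p$ norm at least that of the original set. So \eqref{e:conj} for
all separated sets in $\R^{n+1}$ would imply it for all finite sets in $\R^n$ when
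$p\ge n+1$.

\subsection{Logarithmic bounds}
For the grid, radial examples give $\|\M_{\Omega_H}\|_{L^n}\gtrsim\log H$; see
\cite{DPsurvey}. In the plane this is the true order. Both inequalities of
Section~\ref{s:aux} have only logarithmic losses, but the choice of stopping cubes
in Section~\ref{s:proof} needs thresholds that are powers of $N$. It would be
interesting to know whether $\|\M_{\Omega_H}\|_{L^n}$ is bounded by a power of
$\log H$ when $n\ge3$.

\begin{thebibliography}{99}

\bibitem{Ale} S.~Alesker, \emph{Non-commutative linear algebra and plurisubharmonic
functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003).

\bibitem{Bar} J.~Barrionuevo, \emph{Estimates for some Kakeya-type maximal
operators}, Trans. Amer. Math. Soc. \textbf{335} (1993).

\bibitem{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral
operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

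\bibitem{CV} A.~Carbery and S.~I. Valdimarsson, \emph{The endpoint multilinear
Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. \textbf{264} (2013).

\bibitem{Cor} A.~C\'ordoba, \emph{The Kakeya maximal function and the spherical
summation multipliers}, Amer. J. Math. \textbf{99} (1977).

\bibitem{CF} A.~C\'ordoba and C.~Fefferman, \emph{A weighted norm inequality for
singular integrals}, Studia Math. \textbf{57} (1976).

\bibitem{Dem2} C.~Demeter, \emph{Singular integrals along $N$ directions in
$\R^2$}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem{Dem3} C.~Demeter, \emph{$L^2$ bounds for a Kakeya-type maximal operator in
$\R^3$}, Bull. Lond. Math. Soc. \textbf{44} (2012).

\bibitem{DPalg} F.~Di~Plinio and I.~Parissis, \emph{Maximal directional operators
along algebraic varieties}, arXiv:1807.08255.

\bibitem{DPsurvey} F.~Di~Plinio and I.~Parissis, \emph{Maximal directional singular
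integrals}, arXiv:2610.02483.

\bibitem{FS} C.~Fefferman and E.~M. Stein, \emph{Some maximal inequalities}, Amer.
J. Math. \textbf{93} (1971).

\bibitem{GR} J.~Garc\'ia-Cuerva and J.~L. Rubio de Francia, \emph{Weighted norm
inequalities and related topics}, North-Holland, 1985.

\bibitem{Guth} L.~Guth, \emph{The endpoint case of the Bennett--Carbery--Tao
multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010).

\bibitem{GK} L.~Guth and N.~H. Katz, \emph{Algebraic methods in discrete analogs of
the Kakeya problem}, Adv. Math. \textbf{225} (2010).

\bibitem{Katz} N.~H. Katz, \emph{Maximal operators over arbitrary sets of
directions}, Duke Math. J. \textbf{97} (1999).

\bibitem{Kim} J.~Kim, \emph{Almost-orthogonality principles for certain directional
maximal functions}, arXiv:2004.00141.

\bibitem{KP} J.~Kim and M.~Pramanik, \emph{$L^2$ bounds for a maximal directional
Hilbert transform}, arXiv:1909.05454.

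\bibitem{KM} D.~Y. Kleinbock and G.~A. Margulis, \emph{Flows on homogeneous spaces
and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem{Lu} P.~Lu, \emph{Mixed-norm estimates for directional operators and rough
singular integrals with variable kernels}, arXiv:2612.46930.

\bibitem{NSW} A.~Nagel, E.~M. Stein and S.~Wainger, \emph{Differentiation in
lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978).

\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions},
preprint (2026), github.com/openai/math.

\bibitem{Str} J.-O. Str\"omberg, \emph{Maximal functions associated to rectangles
with uniformly distributed directions}, Ann. of Math. \textbf{107} (1978).

\bibitem{Wan} D.~Wan, \emph{Potential theory in several quaternionic variables},
arXiv:1502.02788.

\bibitem{WW} D.~Wan and W.~Wang, \emph{On the quaternionic Monge--Amp\`ere
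operator, closed positive currents and Lelong--Jensen type formula on the
quaternionic space}, Bull. Sci. Math. \textbf{141} (2017).

\bibitem{WZ} D.~Wan and W.~Zhang, \emph{Quasicontinuity and maximality of
quaternionic plurisubharmonic functions}, J. Math. Anal. Appl. \textbf{424} (2015).

\bibitem{WaZa} H.~Wang and J.~Zahl, \emph{Volume estimates for unions of convex
sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{XW} X.~Wang, \emph{OpenAI's proof of the local smoothing conjecture: A
harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{Zhang} R.~Zhang, \emph{A proof of the multijoints conjecture and Carbery's
generalization}, J. Eur. Math. Soc. \textbf{22} (2020).

\end{thebibliography}
\end{document}
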